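\documentclass{article}
\usepackage{amsmath,amssymb}
\title{On Gordon bases for lattice polygons\\ and symbolic powers of toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newenvironment{proof}{\par\medskip{\it Proof.}\ }{\rule{7pt}{7pt}\par\medskip}
\newenvironment{lproof}{\par\medskip{\it Proof of the lemma.}\ }{\rule{5pt}{5pt}\par\medskip}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\Alg}{{\mathcal R}}
\newcommand{\one}{{\bf 1}}
\newcommand{\xx}{{\bf x}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Tr}{\operatorname{Tr}}
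\newcommand{\sect}[1]{\par\medskip{\large\bf #1}\ }
\begin{document}
\maketitle

\begin{abstract}
We consider an abelian current $e(x_1,x_2)$ whose modes are the integer points
of a convex lattice polygon, subject to the relation $e(x_1,x_2)^{k+1}=0$.
For every polygon we prove that one finite system of inequalities of Gordon
type gives a monomial basis at all levels $k$. It follows that the symbolic
Rees algebra of the corresponding toric surface is finitely generated and has
rational singularities. In particular, the blow-up of projective space along a
Veronese surface of any degree is a Mori dream space.
\end{abstract}

\sect{1. Introduction.}

Let $P\subset\ZZ^2$ be the set of integer points of a convex lattice polygon,
and let $N=|P|$. Take commuting variables $e_u$, $u\in P$, and form the current
$e(x)=\sum_{u\in P}e_ux^u$, where $x^u=x_1^{u_1}x_2^{u_2}$. Let $D_P(k)$ be the
quotient of $\CC[e_u]$ by the coefficients of $e(x)^{k+1}$.

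If the polygon is replaced by a segment, we get the spaces of coinvariants of
the principal subspaces of $\widehat{sl_2}$ (see \cite{FS}, \cite{FF}). They
are the subject of the paper \cite{FL} by Feigin and Loktev. That paper rests
on two structures. The first is a basis of monomials $\prod e_i^{a_i}$, selected
by the Gordon conditions $a_i+a_{i+1}\le k$. It turns the character into a sum
over the integer points of a polyhedron. The second is a product on the direct
sum of the dual spaces. It makes this sum the coordinate ring of a projective
variety.

Both structures make sense for a polygon, but there it is not clear that either
of them is finite. The standard monomials might require new conditions at each
level, and the ring might require infinitely many generators. The first
question was studied by Ait El Manssour and Sattelberger \cite{AS}. For the
rectangles $[0,m]\times[0,2]$ they found a basis, given by the conditions
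$a_u+a_v+a_w\le k$ for the triangles of a certain triangulation. They also
showed that the same recipe fails for wider rectangles.

The second question belongs to commutative algebra. Let $S_P\subset\PP^{N-1}$ be
the toric surface of $P$, and let $I$ be its ideal. Then $\bigoplus_kD_P(k)^*$
is the extended symbolic Rees algebra $\bigoplus_{n\in\ZZ}I^{(n)}$. So we meet
Cowsik's problem on the finite generation of such algebras (see the survey
\cite{GS}). For toric ideals in general the answer is negative, already for
monomial space curves \cite{GNW}. Positive answers are known for rational
normal curves \cite{Co} and for some other varieties with determinantal
equations \cite{Su}.

The same question arises in birational geometry. If $S_P$ is smooth of
codimension at least two, our algebra is the Cox ring of the blow-up of
$\PP^{N-1}$ along $S_P$. For curves, Thaddeus \cite{Th} described the whole
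sequence of flips of such a blow-up. For surfaces, flips were constructed by
Vermeire \cite{V}, by Arcara and Bertram \cite{AB} in the K3 case, and by
Martinez \cite{Ma} in the Veronese case. For the $d$-uple Veronese surface,
\cite{Ma} gives an initial sequence of at most about $d/2$ flips. As far as we
know, finite generation was open for Veronese surfaces of general degree.

In this paper we settle both questions for all polygons. We prove that there
is a finite system of inequalities
\begin{equation}\label{intro}
\sum_{u\in P}w_ua_u\le ck,\qquad c,w_u\in\ZZ_+,\qquad \sum_{u\in P}w_u=4c-1,
\end{equation}
whose solutions in $\ZZ_+^P$ give a monomial basis of $D_P(k)$ for every $k$
(theorem~\ref{basis}). Here $\ZZ_+=\{0,1,2,\dots\}$. We also allow independent
levels on the edges and the vertices of $P$, which play the role of the
parameters $l$, $r$ of \cite{FL}. It follows that $\bigoplus D_P(k)^*$ is a
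finitely generated Gorenstein ring with rational singularities and has a toric
degeneration (theorem~\ref{ring}). This gives the results on symbolic powers
and blow-ups (theorem~\ref{symb}). Our proof shows that the system
(\ref{intro}) exists, but it does not list the inequalities, and we do not
obtain a fermionic formula.

Let us describe the method. The points of $P$ fall into four classes modulo~2,
and each class gives a Hankel determinant of level one. The leading monomial of
the product of these determinants is the product of all the variables. The
level~4 of this product is exactly the anticanonical level. The main step is
to go strictly below this critical value. We do it with determinants that
involve variables outside $P$, and then we remove those variables one at a
time. After that, reduction modulo $p$ and a lemma on convex cones give the
theorem.

Several ingredients come from earlier work. Frobenius splittings defined by a
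polynomial with a squarefree leading term were studied by Knutson \cite{Kn}
and were applied to symbolic powers of determinantal ideals in \cite{DMN}.
Our removal of variables uses Schur complements, as in the theory of moment
matrices \cite{CF}. Lexicographic leading terms of symmetric polynomials in
points of a toric surface were studied by Cavey \cite{Ca}. The idea that a
saturation property together with Diophantine approximation forces finite
generation is due to Shokurov \cite{Sh}.

\sect{2.1}
We call a finite set $Q\subset\ZZ^2$ {\it convex} if it contains all the integer
points of its convex hull. Fix a convex set $P$ with two-dimensional convex
hull. A {\it face} of $P$ is either $P$ itself, or the set of integer points of
an edge, or a vertex. By $\delta_\Phi$ denote the dimension of a face $\Phi$.
Fix any set $\FF$ of faces such that $P\in\FF$.

For $k=(k_\Phi)\in\ZZ_+^\FF$ consider the space
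$$D_P(k)=\CC[e_u:u\in P]\,/\,I_P(k),$$
where the ideal $I_P(k)$ is generated by the elements
$$e_\Phi(x)^{k_\Phi+1},\quad \Phi\in\FF,\ x\in(\CC^*)^2,\qquad
e_\Phi(x)=\sum_{u\in\Phi}e_ux^u .$$
For $\FF=\{P\}$ this is the space from the introduction. It is
finite-dimensional, because the linear forms $e_P(x)$ span all linear forms.
Give $e_u$ the weight $zq^u=zq_1^{u_1}q_2^{u_2}$, and let $d_P(k;q,z)$ be the
character of $D_P(k)$.

\sect{2.2}
To describe the dual space, take variables $y_u$, $u\in\ZZ^2$. We write
$\CC[y_Q]$ for the polynomials in $y_u$, $u\in Q$. Let $\xx_\Phi$ be the vector
whose coordinates are $x^u$ for $u\in\Phi$ and $0$ for $u\notin\Phi$. For
$g\in\CC[y_P]$ set
$$\nu_\Phi(g)=\deg_t\,g(y+t\xx_\Phi),$$
where $x$, $y$, $t$ are independent variables. In the same way, the vector
$(x^u)_{u\in\ZZ^2}$ defines a number $\nu(g)$ for any polynomial $g$ in the
$y_u$, $u\in\ZZ^2$. On $\CC[y_P]$ we have $\nu=\nu_P$. Clearly
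\begin{equation}\label{val}
\nu(gh)=\nu(g)+\nu(h),\quad \nu(g+h)\le\max(\nu(g),\nu(h)),\quad
\nu\Bigl(\frac{\partial g}{\partial y_u}\Bigr)\le\nu(g),
\end{equation}
and the same holds for each $\nu_\Phi$. Let
$$R_P(k)=\{g\in\CC[y_P]:\ \nu_\Phi(g)\le k_\Phi\ \mbox{for all}\ \Phi\in\FF\}.$$
This space is spanned by homogeneous polynomials.

\begin{proposition}\label{dual}
The space $R_P(k)$ is dual to $D_P(k)$.
\end{proposition}

\begin{proof}
Let $e_u$ act as $\partial/\partial y_u$, and pair $h(e)$ with $g(y)$ by
$(hg)(0)$. The polynomial $g$ is orthogonal to $I_P(k)$ if and only if all the
operators $e_\Phi(x)^{k_\Phi+1}$ kill it. By the Taylor formula this means that
$\nu_\Phi(g)\le k_\Phi$.
\end{proof}

By (\ref{val}) the direct sum
$$\Alg_P=\bigoplus_{k\in\ZZ_+^\FF}R_P(k)\,\tau^k\ \subset\
\CC[y_P][\tau_\Phi:\Phi\in\FF]$$
is a commutative algebra. To recover the functional realization of \cite{FL},
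send a homogeneous $g$ of degree $m$ to the symmetric function
$e_P(x^{(1)})\cdots e_P(x^{(m)})g$ of $m$ points of the torus. The condition
$\nu_P(g)\le k_P$ says that this function vanishes when $k_P+1$ points coincide.

\sect{2.3}
Order $\ZZ^2$ by setting $u\prec v$ if $u_2<v_2$, or if $u_2=v_2$ and
$u_1<v_1$. This order is compatible with addition. We order monomials
lexicographically, with $y_u>y_v$ for $u\prec v$. By $\ini(g)$ denote the
leading monomial of $g$. For rational functions we set
$\ini(g/h)=\ini(g)/\ini(h)$. If several rational functions have distinct
leading monomials, then the largest of these is the leading monomial of their
sum.

In the lattice $L=\ZZ^\FF\oplus\ZZ^P$ consider the semigroup
$$\Gamma=\{(k,a):\ k\in\ZZ_+^\FF,\ y^a=\ini(g)\ \mbox{for some nonzero}\
g\in R_P(k)\}.$$

\begin{proposition}\label{gamma}
{\rm(i)} For each $k$, the monomials $e^a$ with $(k,a)\in\Gamma$ form a basis
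of $D_P(k)$.

{\rm(ii)} If $(k,a)\in\Gamma$ and $(k',a')\in L$ satisfies $k'\ge k$ and
$0\le a'\le a$ coordinatewise, then $(k',a')\in\Gamma$.

{\rm(iii)} The semigroup $\Gamma$ generates the group $L$.
\end{proposition}

\begin{proof}
(i) Choose a basis of $R_P(k)$ with distinct leading monomials. Its pairing
with the corresponding monomials $e^a$ is given by a triangular matrix with
nonzero diagonal.

(ii) If $\ini(g)=y^a$ and $a_u>0$, then
$\ini(\partial g/\partial y_u)=y^a/y_u$. Now use (\ref{val}).

(iii) It is enough to use the polynomials $1$ and $y_u$.
\end{proof}

\sect{2.4}
We need a supply of elements of $\Gamma$. For two sequences
$a^1\prec\dots\prec a^m$ and $b^1\prec\dots\prec b^m$ in $\ZZ^2$ consider the
Hankel determinant $H=\det(y_{a^i+b^j})$. For $m=0$ we set $H=1$.

\begin{proposition}\label{hankel}
We have $\nu(H)\le1$ and $\ini(H)=\prod_iy_{a^i+b^i}$.
\end{proposition}

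\begin{proof}
The matrix $(x^{a^i+b^j})$ has rank one, which gives the first statement. The
largest variable in the matrix $(y_{a^i+b^j})$ is $y_{a^1+b^1}$, and it occurs
only in the corner. The second statement follows by induction on $m$.
\end{proof}

Let $Q$ be a convex set and let $\epsilon\in\{0,1\}^2$. Put
$Q_\epsilon=Q\cap(\epsilon+2\ZZ^2)$ and
$$f_\epsilon(Q)=\det\bigl(y_{(u+v)/2}\bigr)_{u,v\in Q_\epsilon}.$$
As $Q$ is convex, this polynomial lies in $\CC[y_Q]$. It is the Hankel
determinant of the sequences $(u+\epsilon)/2$ and $(u-\epsilon)/2$,
$u\in Q_\epsilon$. Hence
\begin{equation}\label{feps}
\nu(f_\epsilon(Q))\le1,\qquad \ini f_\epsilon(Q)=\prod_{u\in Q_\epsilon}y_u .
\end{equation}

Now let $Q=P$ and let $\Phi$ be a face. The point $(u+v)/2$ lies in $\Phi$ if
and only if both $u$ and $v$ do. So the value of our matrix at $y=\xx_\Phi$ has
rank at most one, and it is zero unless $\Phi$ meets $P_\epsilon$. A face meets
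at most $2^{\delta_\Phi}$ of the four classes. Therefore the product of the
four determinants $f_\epsilon(P)$ gives the element
\begin{equation}\label{phi}
\varphi=\bigl((2^{\delta_\Phi})_{\Phi\in\FF},\ \one\bigr)\in\Gamma,
\qquad \one=(1,\dots,1)\in\ZZ^P .
\end{equation}
We shall compare it with the vector
$$\omega=\bigl((\delta_\Phi+2)_{\Phi\in\FF},\ \one\bigr)\in L.$$
We have $2^\delta<\delta+2$ for $\delta=0,1$, and equality holds for $\delta=2$.
For $\delta\ge3$ the inequality is reversed, and this is why our argument stops
at dimension two.

\sect{2.5}
Here is the main result.

\begin{theorem}\label{basis}
There is a finite set $\Sigma$ of pairs $(c,w)\in\ZZ_+^\FF\times\ZZ_+^P$, each
satisfying
\begin{equation}\label{norm}
\sum_{u\in P}w_u=\sum_{\Phi\in\FF}(\delta_\Phi+2)c_\Phi-1,
\end{equation}
such that $\Gamma$ consists of all $(k,a)\in\ZZ^\FF\times\ZZ_+^P$ with
\begin{equation}\label{usl}
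\sum_{u\in P}w_ua_u\le\sum_{\Phi\in\FF}c_\Phi k_\Phi\qquad
\mbox{for all}\ (c,w)\in\Sigma .
\end{equation}
In particular, for every $k\in\ZZ_+^\FF$ the monomials $\prod e_u^{a_u}$
satisfying {\rm(\ref{usl})} form a basis of $D_P(k)$. The integer points in the
interior of the cone spanned by $\Gamma$ form the set $\omega+\Gamma$.
\end{theorem}

\begin{proof}
Let $C\subset L\otimes\RR$ be the convex cone spanned by $\Gamma$. By $\bar C$
and $C^\circ$ denote its closure and its interior. We shall prove that
$\omega\in C^\circ$ and that $C^\circ\cap L\subset\omega+\Gamma$. Then we shall
see that these two facts imply the theorem.

The first lemma removes superfluous variables. For a convex set $Q$ let $G(Q)$
be the set of pairs $(j,a)\in\ZZ_+\times\ZZ_+^Q$ such that $y^a=\ini(g)$ for
some nonzero $g\in\CC[y_Q]$ with $\nu(g)\le j$.

\begin{lemma}\label{descent}
Let $Q'\subset Q$ be convex sets and let $(j,a)\in G(Q)$. Then
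$(j+4n,\ a|_{Q'}+n\one)\in G(Q')$ for some $n\in\ZZ_+$.
\end{lemma}

\begin{lproof}
If $Q'\ne Q$, then some vertex $u$ of the convex hull of $Q$ does not lie in
$Q'$, and the set $Q\setminus\{u\}$ is convex. So by induction we may assume
that $Q'=Q\setminus\{u\}$ for a vertex $u$.

Let $\epsilon$ be the class of $u$. Put $f=f_\epsilon(Q)$, $f'=f_\epsilon(Q')$
and $s=f/f'$. A vertex is not the midpoint of two distinct points of $Q$, so
$y_u$ occurs only in the entry $(u,u)$ of the matrix defining $f$. Hence
$s-y_u$ is a rational function of $y_{Q'}$. By (\ref{feps}) we have
$\ini(s)=y_u$.

We claim that for every $g\in\CC[y_Q]$ with $\nu(g)\le j$ there is $n\in\ZZ_+$
such that
\begin{equation}\label{razl}
(f')^n g=\sum_i g_is^i,\qquad g_i\in\CC[y_{Q'}],\quad \nu(g_i)\le j+n .
\end{equation}
We use induction on the degree $r$ of $g$ in $y_u$. The case $r=0$ is clear.
For $r>0$ let $h$ be the coefficient of $y_u^r$ in $g$. It is proportional to
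$\partial^rg/\partial y_u^r$, so $\nu(h)\le j$. The polynomial
$$\tilde g=(f')^rg-hf^r=(f')^r(g-hs^r)$$
has degree less than $r$ in $y_u$, and $\nu(\tilde g)\le j+r$. By induction
$(f')^{m}\tilde g=\sum\tilde g_is^i$ with $\nu(\tilde g_i)\le j+r+m$. Then
$$(f')^{r+m}g=\sum\tilde g_is^i+(f')^{r+m}h\,s^r,$$
and we get (\ref{razl}) with $n=r+m$.

Now suppose that $\ini(g)=y^a$. The nonzero terms on the right in (\ref{razl})
have distinct leading monomials $\ini(g_i)y_u^i$. So for $i=a_u$ we obtain
$$\ini(g_i)=\ini(f')^n\prod_{v\in Q'}y_v^{a_v}.$$
Multiply $g_i$ by the $n$th powers of the three determinants
$f_{\epsilon'}(Q')$, $\epsilon'\ne\epsilon$. By (\ref{feps}) the product has
$\nu\le j+4n$, and its leading monomial is $\prod_{v\in Q'}y_v^{a_v+n}$.
\end{lproof}

\begin{lemma}\label{inner}
$\omega\in C^\circ$.
\end{lemma}

\begin{lproof}
Let $u^1\prec\dots\prec u^m$ be the points of $P$ with even first coordinate.
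Put $a^i=(i,0)$ and $b^i=u^i-(i,0)$. Each difference $u^{i+1}-u^i$ either has
positive second coordinate or equals $(d,0)$ with $d\ge2$. So both sequences
are strictly increasing. By proposition~\ref{hankel} their Hankel determinant
has $\nu\le1$ and leading monomial $\prod_i y_{u^i}$. Do the same for the
points with odd first coordinate, and multiply the two determinants. The
product has $\nu\le2$ and leading monomial $\prod_{u\in P}y_u$.

This product may involve variables outside $P$, but it lies in $\CC[y_Q]$ for
a large rectangle $Q\supset P$. Lemma~\ref{descent} gives
$(4n+2,(n+1)\one)\in G(P)$ for some $n$. Hence $\Gamma$ contains an element
$(k',(n+1)\one)$ with $k'_P=4n+2$.

Add to it $r\varphi$, where $\varphi$ is given by (\ref{phi}), and put
$M=n+1+r$. We get an element $(k,M\one)\in\Gamma$. Here $k_P=4M-2$, and
$k_\Phi=k'_\Phi+2^{\delta_\Phi}r$ for the other faces. So for large $r$ we have
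$$k_\Phi<(\delta_\Phi+2)M\qquad\mbox{for all}\ \Phi\in\FF .$$
Choose a real $\lambda$ such that $\lambda M>1$ and
$\lambda k_\Phi<\delta_\Phi+2$ for all $\Phi\in\FF$. By
proposition~\ref{gamma}(ii) the cone $C$ contains all the real points
$(\kappa,\alpha)$ with $\kappa_\Phi\ge\lambda k_\Phi$ and
$0\le\alpha_u\le\lambda M$. These points form a neighbourhood of $\omega$.
\end{lproof}

The definitions of $\nu_\Phi$, $R_P(k)$ and $\Gamma$ make sense over any field.
Let $\Gamma_p\subset L$ be the semigroup obtained over $\Fp$.

\begin{lemma}\label{cartier}
If $\gamma\in L$ and $p\gamma+(p-1)\omega\in\Gamma_p$, then $\gamma\in\Gamma_p$.
\end{lemma}

\begin{lproof}
Let $\Tr$ be the linear operator on $\Fp[y_P]$ that sends $y^{pb+(p-1)\one}$ to
$y^b$ and kills all other monomials. Put $K=\Fp(y_P)$ and
$dy=\bigwedge_{u\in P}dy_u$. Recall the Cartier operator $\mathsf C$ on rational
$N$-forms. It is determined by the rules
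$$\mathsf C(g\,dy)=\Tr(g)\,dy,\qquad \mathsf C(h^p\theta)=h\,\mathsf C(\theta),
\qquad g\in\Fp[y_P],\ h\in K.$$
It does not depend on coordinates: the same rules hold for any $N$ generators
of the field $K$ (see \cite[\S1.3]{BK}).

Fix $\Phi\in\FF$ and write $\delta=\delta_\Phi$. Choose points
$u^0,\dots,u^\delta\in\Phi$ such that the vectors $u^i-u^0$, $1\le i\le\delta$,
form a basis of the lattice of integer vectors parallel to $\Phi$. For
$\delta=2$ one can take a triangle of minimal area. For $u\in\Phi$ write
$u-u^0=\sum n_i(u)(u^i-u^0)$. Introduce new generators of $K$:
$$\rho=\frac1{y_{u^0}},\qquad \xi_i=\frac{y_{u^i}}{y_{u^0}}\quad
(1\le i\le\delta),$$
$$\alpha_u=y_u-y_{u^0}\prod_i\xi_i^{n_i(u)}\quad
(u\in\Phi\setminus\{u^0,\dots,u^\delta\}),\qquad
\alpha_u=y_u\quad(u\in P\setminus\Phi).$$
A direct computation gives
\begin{equation}\label{forma}
dy=\pm\rho^{-\delta-2}\,d\rho\wedge d\xi\wedge d\alpha .
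\end{equation}

Substitute $y+t\xx_\Phi$ for $y$ and expand at $t=\infty$. Then $\rho$ has a
simple zero, and $\xi_i$ takes the value $x^{u^i-u^0}$. In $\alpha_u$ the terms
of order $t$ cancel, and its value is $y_u$ minus a linear form in
$y_{u^0},\dots,y_{u^\delta}$ with coefficients in $\Fp(x)$. These $N-1$ values
are algebraically independent. Therefore $\nu_\Phi(g)$ equals the order of the
pole of $g$ along the divisor $\rho=0$.

Now let $\gamma=(k,a)$. By assumption there is $g\in\Fp[y_P]$ with
$$\ini(g)=y^{pa+(p-1)\one},\qquad
\nu_\Phi(g)\le pk_\Phi+(p-1)(\delta_\Phi+2)\quad\mbox{for all}\ \Phi\in\FF.$$
In particular $a\ge0$. The operator $\Tr$ preserves the order of the monomials
that it does not kill. So $\Tr(g)\ne0$ and $\ini(\Tr g)=y^a$.

By (\ref{forma}) the form $\rho^{p(k_\Phi+\delta+2)}g\,dy$ has no pole along
$\rho=0$. Computing $\mathsf C$ in the coordinates $\rho,\xi,\alpha$, we see
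that its image $\rho^{k_\Phi+\delta+2}\Tr(g)\,dy$ has no pole there either. By
(\ref{forma}) again, $0\le\nu_\Phi(\Tr g)\le k_\Phi$. This holds for every
$\Phi\in\FF$, so $\gamma\in\Gamma_p$.
\end{lproof}

\begin{lemma}\label{satur}
If $\gamma\in L$ and $\gamma+\omega\in C^\circ$, then $\gamma\in\Gamma$.
\end{lemma}

\begin{lproof}
Choose a finitely generated subsemigroup $\Gamma'\subset\Gamma$ that generates
the group $L$ and whose cone $C'$ contains $\gamma+\omega$ in its interior. As
$\Gamma'$ is finitely generated, there is $\gamma_0\in L$ with
$\gamma_0+(C'\cap L)\subset\Gamma'$ (see \cite[Ch.~2]{BG}). Hence for all large
$p$
$$p\gamma+(p-1)\omega=p(\gamma+\omega)-\omega\in\Gamma'.$$

Each homogeneous component of $R_P(k)$ is the kernel of an integer matrix that
does not depend on the field. So the generators of $\Gamma'$ come from
polynomials with integer coefficients. Reduction modulo a large $p$ preserves
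their leading monomials and does not increase the numbers $\nu_\Phi$. Thus
$\Gamma'\subset\Gamma_p$, and lemma~\ref{cartier} gives $\gamma\in\Gamma_p$ for
all large $p$.

Write $\gamma=(k,a)$ and take the matrix that defines the component of $R_P(k)$
of degree $\sum a_u$. The monomial $y^a$ is a leading monomial in its kernel if
and only if its column is a linear combination of the columns of smaller
monomials. This is an equality of the ranks of two fixed integer matrices. It
holds modulo all large $p$, so it holds over $\CC$.
\end{lproof}

It remains to use convexity. Call a nonzero linear functional $\ell$
{\it tangent} if $\ell\ge0$ on $\bar C$ and $\{\ell=0\}$ is the only supporting
hyperplane of $\bar C$ at some boundary point. By lemma~\ref{inner} we have
$\ell(\omega)>0$, and we normalize $\ell$ by $\ell(\omega)=1$.

\begin{lemma}\label{integ}
A tangent functional takes integer values on $L$.
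\end{lemma}

\begin{lproof}
Suppose that it does not. Subtracting an integer multiple of $\omega$ from a
suitable vector, we find $v\in L$ with $0<\ell(v)<1$. Let $b$ be the boundary
point from the definition of $\ell$. Since the supporting hyperplane at $b$ is
unique, the open convex cone $C^\circ+\RR b$ is the whole half-space $\ell>0$.
So for some $t_0$ and some $\eta>0$ the ball of radius $\eta$ around $v+t_0b$
lies in $C^\circ$. As $b\in\bar C$, the same is true for $v+tb$ whenever
$t\ge t_0$.

By Dirichlet's theorem on simultaneous approximation, we can choose
$t\ge t_0$ and $b'\in L$ with $b'$ as close to $tb$ as we wish. Since
$\ell(b)=0$, we can arrange that $v+b'\in C^\circ$ and $\ell(v+b')<1$. By
lemma~\ref{satur} we have $v+b'-\omega\in\Gamma$. But $\ell$ is negative on
this vector, which is a contradiction.
\end{lproof}

Now we finish the proof. As $\omega\in C^\circ$, the functionals that are
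non-negative on $\bar C$ and equal to 1 at $\omega$ form a bounded set. By
lemma~\ref{integ} only finitely many of them are tangent. A closed convex set
with non-empty interior is the intersection of its tangent half-spaces
\cite[Theorem 18.8]{Ro}. So $\bar C$ is a polyhedral cone, and each of its
facets is given by an integral functional $\ell$ with $\ell(\omega)=1$.

If $\gamma\in\bar C\cap L$, then $\gamma+\omega\in C^\circ$ by
lemma~\ref{inner}. Together with lemma~\ref{satur} this gives
\begin{equation}\label{itog}
\Gamma=\bar C\cap L,\qquad C^\circ\cap L=\omega+\Gamma .
\end{equation}

Write the functional of a facet as
$\ell(k,a)=\sum c_\Phi k_\Phi-\sum w_ua_u$. The equality $\ell(\omega)=1$ is
(\ref{norm}). We have $c_\Phi\ge0$, because $(k,0)\in\Gamma$ for all $k\ge0$.
Suppose that $w_u<0$ for some $u$. By proposition~\ref{gamma}(ii) we may replace
$a_u$ by zero without leaving $\bar C$, so $\ell\ge|w_u|a_u$ on $\bar C$. Then
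our facet lies in the hyperplane $a_u=0$, and its inequality is $a_u\ge0$. We
take for $\Sigma$ the set of pairs $(c,w)$ of all the other facets. The
statement on the basis now follows from proposition~\ref{gamma}(i).
\end{proof}

For $\FF=\{P\}$ the conditions (\ref{usl}) have the form (\ref{intro}). Those
with $c=1$ are sums of three terms, like the triangle conditions of \cite{AS}.

\sect{2.6}
Let $\Pi_P(k)$ be the polyhedron in $\RR_+^P$ defined by the inequalities
(\ref{usl}). It is bounded, because its recession cone $\Pi_P(0)$ is rational
and contains no nonzero integer point. Indeed, $D_P(0)=\CC$.

\begin{corollary}\label{points}
We have
$$d_P(k;q,z)=\sum_{a\in\ZZ^P\cap\Pi_P(k)}\ \prod_{u\in P}(zq^u)^{a_u}.$$
The series $Z(\tau,q,z)=\sum_kd_P(k;q,z)\tau^k$ is a rational function, and
$$Z(\tau^{-1},q^{-1},z^{-1})=(-1)^{N+|\FF|}
\prod_{\Phi\in\FF}\tau_\Phi^{\delta_\Phi+2}\,\prod_{u\in P}(zq^u)\cdot
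Z(\tau,q,z).$$
\end{corollary}

\begin{proof}
The first formula restates theorem~\ref{basis}. Consider the generating
function of the integer points of a pointed rational cone of dimension $n$. By
Stanley's reciprocity theorem it is rational, and inverting the variables turns
it into $(-1)^n$ times the generating function of the interior integer points
(see \cite[Ch.~6]{BG}). Now use (\ref{itog}).
\end{proof}

So by Brion's theorem \cite{Br} the character is a sum of contributions of the
vertices of $\Pi_P(k)$. For a segment, a decomposition of this kind gives the
bosonic formula of \cite{FL}. In the case $\FF=\{P\}$ we have
$\Pi_P(k)=k\,\Pi_P(1)$, and setting $q_1=q_2=z=1$ we get the following
statement.

\begin{corollary}
Let $\FF=\{P\}$. Then $\dim D_P(k)$ is given for all $k\ge0$ by a
quasi-polynomial $d(k)$ of degree $N$. It satisfies
$$d(-1)=d(-2)=d(-3)=0,\qquad d(-4-k)=(-1)^Nd(k).$$
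\end{corollary}

\sect{2.7}
Next we turn to the algebra $\Alg_P=\bigoplus D_P(k)^*$.

\begin{theorem}\label{ring}
The algebra $\Alg_P$ is finitely generated, normal and Gorenstein, and it has
rational singularities. It has a flat degeneration to the semigroup algebra
$\CC[\Gamma]$.
\end{theorem}

\begin{proof}
Extend our order to the monomials $\tau^ky^a$ by comparing first the vectors
$k$ lexicographically. The leading monomials of $\Alg_P$ span the algebra
$\CC[\Gamma]$. By (\ref{itog}) and Gordan's lemma this algebra is finitely
generated and normal. By Hochster's theorem it is Cohen--Macaulay. By the
Danilov--Stanley theorem its canonical module is spanned by
$C^\circ\cap L=\omega+\Gamma$, so it is Gorenstein (see \cite[Ch.~6]{BG}).

Now we use the following results of \cite[\S2]{CHV}. Let $A$ be a graded
subalgebra of a polynomial ring over $\CC$ whose initial algebra $\ini(A)$ is
finitely generated. Then $A$ is finitely generated and has a flat degeneration
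to $\ini(A)$. If $\ini(A)$ is normal, then $A$ is normal and has rational
singularities. If $\ini(A)$ is Gorenstein, then so is $A$.
\end{proof}

For $\FF=\{P\}$ put $\MM_P=\operatorname{Proj}\Alg_P$. This is the two-variable
analogue of the variety $\MM_N$ of \cite{FL}.

\begin{corollary}
The variety $\MM_P$ is normal and projective of dimension $N$. Its dualizing
sheaf is ${\mathcal O}(-4)$. For $k\ge0$ and $i>0$ we have
$$H^0(\MM_P,{\mathcal O}(k))=D_P(k)^*,\qquad H^i(\MM_P,{\mathcal O}(k))=0.$$
\end{corollary}

\begin{proof}
The ring $\Alg_P$ is Gorenstein of dimension $N+1$. By corollary~\ref{points}
its canonical module is $\Alg_P(-4)$. So its local cohomology at the vertex is
concentrated in cohomological degree $N+1$ and in levels $k\le-4$.
\end{proof}

\sect{2.8}
Let $S_P\subset\PP^{N-1}$ be the closure of the set of points $(x^u)_{u\in P}$.
Every normal projective toric surface embedded by a complete linear system is
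of this form. Let $I\subset\CC[y_P]$ be its ideal. For $n>0$ the symbolic power
$I^{(n)}$ consists of the polynomials that vanish to order at least $n$ at a
general point of the cone over $S_P$. For $n\le0$ we set $I^{(n)}=\CC[y_P]$.

Recall that a normal projective variety $X$ is {\it of Fano type} if it carries
an effective ${\mathbb Q}$-divisor $\Delta$ such that the pair $(X,\Delta)$ is
Kawamata log terminal and $-K_X-\Delta$ is ample.

\begin{theorem}\label{symb}
{\rm(i)} For every polygon $P$ the symbolic Rees algebra
$\bigoplus_{n\ge0}I^{(n)}$ is finitely generated and has rational
singularities. In particular, it is Cohen--Macaulay. The extended algebra
$\bigoplus_{n\in\ZZ}I^{(n)}$ has the same properties and is Gorenstein.

{\rm(ii)} If $S_P$ is smooth, then the blow-up of $\PP^{N-1}$ along $S_P$ is a
Mori dream space of Fano type for all $N\ge4$. This applies to the $d$-uple
Veronese surface for every $d\ge2$.
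\end{theorem}

\begin{proof}
Let $\FF=\{P\}$, and let $g\ne0$ be homogeneous of degree $m$. We have
$g(y+t\xx_P)=t^mg(\xx_P+y/t)$. So the order of vanishing of $g$ at a general
point of the cone is $m-\nu_P(g)$. It follows that $R_P(k)$ and $I^{(m-k)}$
have the same component of degree $m$. For $n>m$ the ideal $I^{(n)}$ is zero in
degree $m$. Therefore
$$\Alg_P\cong\bigoplus_{n\in\ZZ}I^{(n)},\qquad n=m-k,$$
and the statement on the extended algebra is theorem~\ref{ring}.

Grade $\Alg_P$ by $n$ and adjoin a variable $\sigma$ of degree $-1$. The
component of degree zero in $\Alg_P[\sigma]$ is $\bigoplus_{n\ge0}I^{(n)}$. It
is a ring of $\CC^*$-invariants, so it is finitely generated. By Boutot's
theorem \cite{Bo}, passing to the invariants of a reductive group preserves
rational singularities. This proves (i).

Let $X$ be the blow-up in (ii). For $N=4$ we have $X=\PP^3$, so assume that
$N\ge5$. Then the Picard group of $X$ is freely generated by the hyperplane
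class $H$ and the exceptional divisor $E$. The space $H^0(X,mH-nE)$ is the
component of degree $m$ of $I^{(n)}$. So $\Alg_P$ is the Cox ring of $X$, and
$X$ is a Mori dream space. Gorenstein rational singularities are canonical,
hence log terminal. By \cite[Theorem 1.1]{GOST}, a ${\mathbb Q}$-factorial Mori
dream space over $\CC$ whose Cox ring has log terminal singularities is of Fano
type.
\end{proof}

For example, let $P$ be the unit square. The ideal $I$ is generated by
$y_{00}y_{11}-y_{10}y_{01}$, and its symbolic powers are the ordinary ones. The
conditions (\ref{usl}) are
$$a_{00}+a_{10}+a_{01}\le k,\qquad a_{10}+a_{01}+a_{11}\le k,$$
and $\MM_P$ is the four-dimensional quadric.

The number 4 in (\ref{forma}) depends only on the dimension of the surface,
whereas the four determinants of section 2.4 use the toric structure. We expect
that the positivity of the anticanonical class can replace this structure.

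\begin{conjecture}
Theorem~\ref{symb} remains true for every smooth del Pezzo surface embedded by
a complete linear system.
\end{conjecture}

\end{document}
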